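\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\rb}{\bar{r}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tm}{\widetilde{\mathfrak m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
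\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Base change for torsion classes]{On solvable base change for torsion\\ classes of Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the base change theorem of Langlands to the mod $p$ cohomology of $GL_2$ over an imaginary quadratic field $K$. We show that a Hecke eigenclass whose Galois representation has large image has a base change to every CM field which is solvable over $K$ of degree prime to $p$. The class need not lift to characteristic zero, and there is no condition on its weight, its level or its behaviour at $p$.
\end{abstract}

\maketitle

\section{Introduction}
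By a theorem of Langlands \cite{La}, extended to $GL_n$ by Arthur and Clozel \cite{AC}, an automorphic representation of $GL_2$ over a number field has a base change to every solvable Galois extension. On the Galois side, base change is restriction to a subgroup. Rajan combined this dictionary with Tate's vanishing theorem and its analogue for Weil groups \cite{R1} to describe the image of solvable base change; see \cite{R2} and \cite{CR}. These results on base change rest on the trace formula, and so concern complex coefficients.

Restriction makes equally good sense modulo $p$. For a CM field $F$ and a neat level $U$, put
\[ X_U=GL_2(F)\backslash GL_2(\mathbf{A}_F)/U\,U_\infty\R_{>0}, \]
where $U_\infty$ is a maximal compact subgroup at infinity. Call $\bar s:G_F\to GL_2(\bar\F_p)$ \emph{modular} if for some $U$ there is a Hecke eigenclass in $H^*(X_U,\bar\F_p)$ for which $X^2-T_{v,1}X+q_vT_{v,2}$ is the characteristic polynomial of $\bar s(\Frob_v)$ at almost all $v$. The level is arbitrary at $p$, so this covers all weights. Scholze \cite{Sch} attached such a representation to every eigenclass.

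When $F$ is imaginary quadratic, $X_U$ is a union of hyperbolic $3$-manifolds. Their homology typically has much torsion, and an eigenclass is not in general expected to lift to characteristic zero (see \cite{BV, CV}). It is natural to ask whether such a class still has a base change. We prove:

\begin{theorem}\label{main}
Let $K$ be an imaginary quadratic field, let $p\geq 7$, and let $\rb:G_K\to GL_2(\bar\F_p)$ be modular. Assume that the image of $\rb$ contains $SL_2(\F_p)$, and that the field cut out by the associated projective representation is not Galois over $\Q$. Let $L$ be a CM field which is a solvable Galois extension of $K$ of degree prime to $p$. Then $\rb|_{G_L}$ is modular.
\end{theorem}

The fields $L$ are the composita of $K$ with the totally real solvable extensions of $\Q$ of degree prime to $p$. The second hypothesis on $\rb$ says that it is independent of its complex conjugate.

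The closest earlier results are of two kinds. Treumann and Venkatesh \cite{TV} obtained cyclic base change of degree $p$ for mod $p$ classes by Smith theory, which requires the degree to equal the characteristic. Lipnowski \cite{Lip} compared orders of torsion groups under cyclic base change by means of analytic torsion, as Calegari and Venkatesh \cite{CV} had done for the Jacquet--Langlands correspondence. Such comparisons do not identify Hecke eigenvalues. The automorphy lifting theorems over CM fields \cite{ACC, CN} start from a cusp form in characteristic zero, and so do not apply here.

We outline the proof. Following \cite{Sch} and \cite{ACC}, we place the class in the boundary of the Shimura variety of $U(2,2)$, in the middle degree. It is then congruent to cusp forms, and these have a base change to $L$. The difficulty is to return from $U(2,2)$ to $GL_2$ over $L$. Put $f=[L:K]$, and suppose that the boundary over $L$ does not contribute. Then the patched cohomology of the Shimura variety is a Cohen--Macaulay module. Away from the reducible locus, the Galois action splits it into the twists of one sheaf by $2f+1$ consecutive powers of a line bundle. Near a suitable reducible point, this line bundle and its inverse are each generated by $f$ sections. Two Koszul complexes then show that so many consecutive twists cannot all be Cohen--Macaulay.

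This last phenomenon is familiar for semi-invariants of tori \cite{St}. Its use here was suggested by the conjectural description of the cohomology of Shimura varieties by coherent sheaves \cite{EGH}. We also use the patching of Calegari and Geraghty \cite{CG} in Scholze's ultrafilter form \cite{Sch2}, the method of Mazur and Rubin \cite{MR} for changing Selmer groups by twisting, and a variant of the semisimplicity arguments of \cite{BLR} and \cite{Ne}. We rely on Mok's classification \cite{Mok} for $U(2,2)$. For the prerequisites of that work, in particular the twisted weighted fundamental lemma, see \cite{AGI}.

\section{The residual representation}
Let $L^+$ be the maximal real subfield of $L$, and $G=\Gal(L/K)=\Gal(L^+/\Q)$. We may assume $f=|G|\geq 2$. The letter $F$ stands for $K$ or $L$, and $f_F=[F^+:\Q]$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. We enlarge $\cO$ whenever convenient.

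Let $c$ be a complex conjugation and $\epsilon$ the cyclotomic character, of Hodge--Tate weight $-1$. For a two dimensional representation $s$ put $s'=(s^{c})^\vee\otimes\epsilon^{-3}$. Set
\[ \bar\rho=\rb\oplus\rb',\qquad M^+=\Hom(\rb',\rb)=\rb\otimes\rb^c\otimes\epsilon^3,\qquad M^-=(M^+)^\vee. \]
Modularity is preserved by twisting and by $\bar s\mapsto\bar s'$.

By Dickson's theorem the projective image of $\rb$ is $PSL_2(k_0)$ or $PGL_2(k_0)$ for a finite field $k_0$. The projective kernels of $\rb$ and $\rb^c$ are different. By Goursat's lemma, and on taking commutators, the image of $(\rb,\rb^c)$ contains $SL_2(k_0)\times SL_2(k_0)$ as a normal subgroup of index prime to $p$. This subgroup is perfect, so \emph{it persists on restriction to any solvable extension of $K$}. We use this constantly.

\begin{lemma}\label{twist}
After twisting $\rb$ by a Dirichlet character, there is a finite set $S$ of primes, containing $p$, the primes ramified in $L$ and those dividing the level of $\rb$, such that:
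\begin{enumerate}
\item $H^0(L_w,M^\pm)=H^2(L_w,M^\pm)=0$ for every place $w$ above $S$.
\item For some $q_0\in S$, different from $p$ and unramified in $L$, inertia at $q_0$ acts on $\rb\oplus\rb^c$ by scalars. These scalars include $\F_p^*$ and an element $\xi$ such that $|\F_p(\xi^2)|>4f+1$, and $\xi^2$, $\xi^{-2}$ are not conjugate over $\F_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S_0$ consist of the primes required to be in $S$, and let $n_0$ be the degree over $\Q$ of the extension of $L(\zeta_p)$ cut out by $\rb\oplus\rb^c$. Take a prime $m>\max(p,n_0,4f+1)$ and a prime $\ell$ dividing $(p^m-1)/(p-1)$. Then $p$ has odd order $m$ modulo $\ell$, and $\ell>m$. By the Chebotarev theorem there is a prime $q_0\notin S_0$, congruent to $1$ modulo $(p-1)\ell$, modulo which no prime of $S_0$ is an $\ell$-th power. Twist by a character $\psi$ of conductor $q_0$ and order $(p-1)\ell$, and put $S=S_0\cup\{q_0\}$. Part (2) holds with $\xi$ of order $\ell$. For $l\in S_0$, the $n_0$-th power of a Frobenius element acts on $M^\pm$ and $M^\pm(1)$ by a scalar $\psi(l)^{\pm2n_0}\neq1$. At $q_0$, inertia acts on them by nontrivial scalars. Local duality gives (1).
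\end{proof}

A \emph{Taylor--Wiles place of level $N\geq1$} is a place $v$ of $F^+$, above a prime $q\notin S$, such that $q\equiv1 \bmod p^N$, $q$ splits completely in $L$, and $\bar\rho(\Frob_w)$ has four distinct eigenvalues for $w|v$. A set $Q$ of such places is \emph{good} if the classes in $H^1(G_{F,S},\ad\rb(1))$ that vanish at all places above $Q$ form a space of dimension at most $h^0(G_F,\ad\rb(1))$. Later we shall add primes to $S$, and these notions then refer to the larger set.

\begin{lemma}\label{TW}
There are infinitely many Taylor--Wiles places of each level $N$. Any finite set of them can be made good by adding a fixed number of places, independent of $N$. If $Q$ is good, the deformation ring of $\rb|_{G_{F,S\cup Q}}$, framed at the places above $S$, is topologically generated by $4|Q|-4f_F$ elements over the completed tensor product of the local lifting rings at those places.
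\end{lemma}
\begin{proof}
Let $\Omega$ be the extension of $L(\zeta_{p^N})$ cut out by $\rb\oplus\rb^c$. There is $\sigma\in G_{L(\zeta_{p^N})}$ with eigenvalues $2^{\pm1}$ on $\rb$ and $3^{\pm1}$ on $\rb'$. These four are distinct, which gives the first assertion.

As $p\geq7$, the groups $H^0$ and $H^1$ of $SL_2(k_0)^2$ on $\ad^0\rb$ vanish. Hence $H^1(\Omega/F,\ad^0\rb(1))=0$. The quotient of $\Gal(\Omega/F)$ by $SL_2(k_0)^2$ has a central cyclic Sylow $p$-subgroup, so $h^1(\Omega/F,k(1))\leq h^0(G_F,k(1))$. If a class $x$ is nonzero on $G_\Omega$, its values there span a submodule containing $\ad^0\rb$ or the scalars. So $x(\sigma h)\notin(\sigma-1)\ad\rb$ for some $h\in G_\Omega$. A prime of degree one with Frobenius $\sigma h$ gives a Taylor--Wiles place at which $x$ does not vanish. This proves the second assertion. The third is the usual Greenberg--Wiles computation \cite[\S6.2]{ACC}: each of the $2|Q|$ places of $F$ above $Q$ contributes $2$, and each complex place contributes $-4$.
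\end{proof}

\section{Cohomology of unitary groups}
Let $\tX_{\tU}$ be the locally symmetric space of level $\tU$ of the quasi-split group $U(2,2)$ attached to $F/F^+$. It has complex dimension $d=4f_F$. Let $\partial\tX_{\tU}$ be its Borel--Serre boundary. Our levels $\tU$ are hyperspecial outside $S$, and lie in the principal congruence subgroup of level $p$.

For a set $Q$ of Taylor--Wiles places, let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^*)^4$. Define $\tU_1(Q)$ by taking the Iwahori subgroup at each $v\in Q$, and passing to the kernel of the map to $\Delta_Q$. Hecke algebras are generated by the spherical operators at the places outside $S\cup Q$ which split in $F$. Let $\tm$ be the maximal ideal attached to $\bar\rho|_{G_F}$. We recall four facts.

\begin{description}
\item[U1] At all these levels, $H^i(\tX,k)_{\tm}=0$ for $i<d$, and $H^i_c(\tX,k)_{\tm}=0$ for $i>d$. This is the theorem of Caraiani and Scholze \cite{CS}, in the form due to Koshikawa \cite{Ko}; see \cite[\S2.1]{CN}. It requires a completely split prime $q$ at which no ratio of two Frobenius eigenvalues of $\bar\rho$ equals $q$. Any Taylor--Wiles prime will do.

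\item[U2] Since $\bar\rho$ is a sum of two irreducible representations of dimension two, $H^*(\partial\tX)_{\tm}$ is the localized cohomology of the Siegel stratum \cite[Theorem 2.4.2 and its proof]{ACC}. This stratum is a disjoint union of torus bundles over spaces $X_U$. An eigensystem on $X_U$ attached to $s$ gives the one attached to $s\oplus s'$. If $\tU$ is decomposed with respect to the Siegel parabolic, with Levi part $U$, one of the bundles has base $X_U$. Its Leray spectral sequence has $E_2^{i,j}=H^i(X_U,\wedge^j\mathfrak n^\vee)$, where $\mathfrak n$ is an $\cO$-lattice in the Lie algebra of the unipotent radical. It is equivariant for the Hecke algebra and, at level $\tU_1(Q)$, for $\Delta_Q$ (\cite{NT}, \cite[\S4.2]{ACC}).

\item[U3] By \cite[Theorems 2.5.1, 2.5.2]{Mok}, a discrete automorphic representation of $U(2,2)$ with cohomology for constant coefficients has a parameter $\boxplus\,\Pi_i[d_i]$, with each $\Pi_i$ cuspidal and conjugate self-dual. Conversely, let $\Pi$ be a conjugate self-dual cuspidal representation of $GL_4(\mathbf{A}_F)$ of weight zero. Then every member of its packet is cuspidal and contributes to $H^d$ at some level. At a given finite place, a family of tempered packets has members of bounded level if and only if the parameters have finitely many inertial types. (Tempered packets are induced from discrete ones, and in both cases only finitely many discrete packets occur up to unramified twist.)

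\item[U4] Such a $\Pi$ is tempered. It has a semisimple Galois representation $\rho_\Pi\simeq(\rho_\Pi^c)^\vee\otimes\epsilon^{-3}$, de Rham with weights $0,1,2,3$, which is compatible with the local Langlands correspondence at every finite place (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}).
\end{description}

\emph{From now on we assume that $\rb|_{G_L}$ is not modular.} By U2, $H^*(\partial\tX,k)_{\tm}=0$ for $F=L$ at every level. By Langlands' theorem, neither $\rb$ nor $\rb'$ comes from a cohomological cusp form over $K$. Hence for $F=K$ the corresponding parts of the cohomology of $X_U$, in any weight, and of $\partial\tX$ vanish in characteristic zero. Let $T_Q(\tU)$ be the Hecke algebra of $H^d(\tX_{\tU_1(Q)},\cO)_{\tm}$.

\begin{proposition}\label{hecke}
\begin{enumerate}
\item $T_Q(\tU)$ is reduced and $\cO$-flat. It is generated by the values of a continuous pseudocharacter $t_Q$ of $G_{F,S\cup Q}$, whose specializations are traces of representations $\rho_\Pi$ with $\Pi$ cuspidal. Above $p$ these have finitely many inertial types, independently of $Q$. A generator of tame inertia above $v\in Q$ has characteristic polynomial $\prod_{i=1}^4(X-\delta_{v,i})$ on the cohomology, where the $\delta_{v,i}$ generate the four cyclic factors of $\Delta_Q$ at $v$.
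\item Given $\tU$ over $K$, there is $\tU_L$ over $L$ with the following property. If $Q'$ contains all the places above $Q$, there is a homomorphism $T_{Q'}(\tU_L)\to T_Q(\tU)$ taking $t_{Q'}$ to $t_Q|_{G_L}$.
\item For $F=L$, the cohomology has a direct summand $H_Q$, cut out by Hecke operators at $Q$, which is faithful over $T_Q(\tU)$. It is free over $\cO[\Delta_Q]$ of rank independent of $Q$, and $\Delta_Q$ acts on it through $T_Q(\tU)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By U1, $H^d_{\tm}$ is torsion free. In characteristic zero it is interior, so it comes from the discrete spectrum. Neither $\rb$ nor $\rb'$ is conjugate self-dual up to twist, and they are not twists of each other. Hence the parameter in U3 is a single cuspidal $\Pi$. Now (1) follows from U3, U4 and the Chebotarev theorem.

At $w|v\in Q$, any lift of $\bar\rho$ is a sum of four tame characters, with distinct reductions and of $p$-power order on inertia. So $\Pi_w$ is an irreducible principal series with vectors of level $\tU_1(Q)$.

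On no intermediate field of $L/K$ is $\bar\rho$ isomorphic to a twist of itself by a nontrivial character. So the base change of $\Pi$ to $L$ stays cuspidal \cite{AC}. Above $S$ these base changes have finitely many inertial types, and by U3 they all occur at a level $(\tU_L)_1(Q')$. This gives (2), as $T_Q(\tU)$ is reduced and flat.

For $F=L$ we have $H^*_{c,\tm}=H^*_{\tm}$, so by U1 the mod $p$ cohomology is concentrated in degree $d$. Hence $H^d_{\tm}$ is free over $\cO[\Delta_Q]$. An ordering of the eigenvalues of $\bar\rho(\Frob_w)$ at each $v\in Q$ defines, as usual, a summand to which each $\Pi_w$ contributes one line. Its rank is that of $H^d(\tX_{\tU},\cO)_{\tm}$. On this line, $\delta_{v,i}$ acts by a value of the $i$-th tame character. By Hensel's lemma these values come from $T_Q(\tU)$.
\end{proof}

For $\tau\in G$ fix a lift $\tilde\tau\in G_K$, and write $\rho^\tau(g)=\rho(\tilde\tau^{-1}g\tilde\tau)$.

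\begin{proposition}\label{ES}
Let $F=L$ and fix $\tU$. There is a finite solvable Galois extension $L'$ of $\Q$, containing $L$ and unramified outside $S$, with the following property. For every $Q$, the group $G_{L'}$ acts on $H_Q$, commuting with $T_Q(\tU)$. There is a character $\nu:G_{L'}\to T_Q(\tU)^*$ such that each $g\in G_{L'}$ acts on $H_Q$ as a root of the characteristic polynomial of
\begin{equation}\label{V}
\nu(g)\bigotimes_{\tau\in G}\wedge^2\rho^\tau(g).
\end{equation}
Here $\rho$ is a formal representation with trace $t_Q$; the coefficients of the polynomial are universal expressions in $\nu(g)$ and values of $t_Q$.
\end{proposition}
\begin{proof}
Consider the Shimura variety of the group of unitary similitudes with rational multiplier. Its reflex field is $\Q$. Extend $\tU_1(Q)$ to a level for this group, independently of $Q$ at $S$, and with multiplier onto $\Z_l^*$ at each $l\notin S$. Then $\tX_{\tU_1(Q)}$ is a fibre of the multiplier map. It is open and closed, and is defined over $\Q(\zeta_M)$ for a sufficiently divisible $M$ supported on $S$. Let $L'$ be the compositum of $L(\zeta_M)$ and the ray class field of $K$ modulo $M$.

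Let $l$ be prime to $S$ and $Q$, and split completely in $L'$. The similitude group over $\Q_l$ is $\mathbb G_m\times GL_4^f$, and the representation of its dual group given by the Shimura datum is a character times $\bigotimes\wedge^2$. By the congruence relation (\cite{We}, \cite{Wu}), Frobenius at $l$ satisfies the corresponding Hecke polynomial on $H^d_c$. Up to twist, $\wedge^2$ is self-dual. So this polynomial is that of (\ref{V}), where $\nu(\Frob_l)$ is a fixed monomial in $l$, the $\det\rho^\tau(\Frob_l)$, and the central operator at a prime of $K$ above $l$. That prime has a generator congruent to $1$ modulo $M$, so the central operator acts through $\Delta_Q$. By class field theory $\nu$ extends to a continuous character. The Chebotarev theorem gives the relation for all $g$.
\end{proof}

\section{Patching and reducible points}
Fix a non-principal ultrafilter on the positive integers; ``for most $N$'' means for $N$ in a set of the ultrafilter. Let $\Gamma_F$ be the ultrapower of $G_F$. It contains $G_F$ diagonally. A sequence of maps from $G_F$ to a finite set has a \emph{limit}, defined on $\Gamma_F$. In this way we regard $\rb$, $\epsilon$ and Dirichlet characters as representations of $\Gamma_F$.

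\begin{lemma}\label{patch}
Let $\Lambda=\cO[[y_1,\dots,y_n]]$. Let $H_N$ be nonzero $\Lambda$-modules generated by $m$ elements, and $T_N\subset\End_\Lambda(H_N)$ commutative local $\Lambda$-algebras with residue field $k$. Let $H$ be the inverse limit over $j$ of the ultraproducts of the $H_N/\m_\Lambda^j$. Let $\T$ be the image of $\prod T_N$ in $\End_\Lambda(H)$.

Then $\T$ is a finite local $\Lambda$-algebra, and for each open ideal $J$ the map to $\T/J$ is a limit of homomorphisms $T_N\to\T/J$. Conversely, a homomorphism $z:\prod T_N\to\cO$ which is, modulo each $\varpi^j$, a limit of local homomorphisms $T_N\to\cO/\varpi^j$ factors through $\T$.
\end{lemma}
\begin{proof}
For most $N$ we have $H_N/\m_\Lambda^j=H/\m_\Lambda^j$, and $T_N$ has the same image as $\T$ in the endomorphisms of this finite module. The kernels of $\T$ on these modules are cofinal among the open ideals. This gives the first assertions. If $x=(x_N)$ kills $H$, then $x_NH_N\subset\m_\Lambda^jH_N$ for most $N$. So $x_N^m\in\m_\Lambda^jT_N$ by the Cayley--Hamilton theorem, and $z(x)^m\in\varpi^j\cO$ for all $j$.
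\end{proof}

We recall some facts from \cite[Theorem 1.4.4, Proposition 1.5.1, Theorem 1.5.5]{BC}. Let $A$ be a complete Noetherian local $\cO$-algebra with residue field $k$, and $t$ a pseudocharacter of $G_F$ or $\Gamma_F$ with values in $A$ lifting $\tr\bar\rho$. The quotient of the group algebra by the kernel of $t$ is a generalized matrix algebra
\[ \cE=\begin{pmatrix}M_2(A)&M_2(B)\\ M_2(C)&M_2(A)\end{pmatrix},\qquad BC\subset\m_A. \]
The diagonal idempotents $e_1,e_2$ can be taken to be the polynomials, given by Hensel's lemma, in a fixed element of $G_L$ with four distinct eigenvalues on $\bar\rho$. The ideal $BC$ is generated by the $t(e_1ge_2h)$. It is the smallest ideal modulo which $t$ is the sum of the traces of a lift of $\rb$ and a lift of $\rb'$. If $A\to A'$ kills $BC$, each element of $\Hom_A(B,A')$ defines an $\cE$-module which is an extension of the second lift by the first. For $A'=k$, a nonzero element gives a non-split extension. If $A$ is reduced, then $B$ and $C$ are fractional ideals, and $x\mapsto(t(xg_i))_i$ embeds $\cE$ in a finite free $A$-module for suitable $g_i$.

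Let $Q_N$ be sets of Taylor--Wiles places of level $N$, of cardinality $|Q|$ independent of $N$.

\begin{definition}
A lift $s:\Gamma_F\to GL_2(A)$ of $\rb$ is \emph{pro-cuspidal} (for $S$ and the $Q_N$) if there is a level $\tU$ with the following property. For every open ideal $J$, $s\bmod J$ is a limit of continuous representations $s_N$ of $G_{F,S\cup Q_N}$ such that, for most $N$, $t_{Q_N}\mapsto\tr(s_N\oplus s_N')$ defines a homomorphism $T_{Q_N}(\tU)\to A/J$.
\end{definition}

Decomposition groups are topologically finitely generated. So on each of them $s\bmod J$ agrees with $s_N$ for most $N$, and $s$ is continuous there.

\begin{proposition}\label{dim}
Let $s:\Gamma_F\to GL_2(A)$ be pro-cuspidal.
\begin{enumerate}
\item If $A=\cO$, then $s\oplus s'$ is de Rham above $p$ with weights $0,1,2,3$.
\item Suppose that the $Q_N$ are good, and that $A$ is a domain of characteristic $p$, finite over the closed subring generated by the traces of $s$. Then $\dim A\leq4|Q|-2f_F+1$.
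\end{enumerate}
\end{proposition}
\begin{proof}
Fix $w|p$. Let $R_w$ be the reduced flat quotient of the lifting ring of $\bar\rho|_{G_{F_w}}$ whose points are potentially semistable, with weights $0,1,2,3$ and one of the inertial types in Proposition \ref{hecke}(1) \cite{Ki}. We claim that $s\oplus s'$ is an $A$-point of $R_w$. This implies (1).

Take $T=T_{Q_N}(\tU)$, with its fractional ideals $B,C$. The algebra $\cE$ gives a representation of $G_F$ over the reduced flat ring
\[ T[Bx,Cx^{-1}]\subset T[1/p][x^{\pm1}]. \]
Complete this ring at $(\m_T,Bx,Cx^{-1})$; it stays reduced and flat. At each point of $T[1/p]$, $B$ and $C$ are both zero or both nonzero. Hence every $\bar\Q_p$-point of the completion gives a conjugate of some $\rho_\Pi$, and the local representation defines a map from $R_w$. Modulo $(Bx,Cx^{-1})$ the ring is $T/BC$ and the representation is split. So $s_N\oplus s_N'$ is a point of $R_w$ for most $N$, and the claim follows.

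For (2), let $\cX_n$ be the stack of \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $F_w$. We use the following from \cite[Propositions 3.6.3, 4.8.10, Theorems 4.8.12, 5.1.22, 6.5.1]{EG}.
\begin{itemize}
\item The lifting rings are versal rings of $\cX_n$.
\item $\operatorname{Spf}R_w/\varpi$ maps to a closed substack $\mathcal Z\subset\cX_4$ which is algebraic and of finite type over $k$.
\item Endomorphisms of a $(\varphi,\Gamma)$-module are $H^0$ of a perfect complex in degrees $[0,2]$, compatible with base change.
\item $\cX_{2,\mathrm{red}}$ is algebraic of dimension $[F_w:\Q_p]$. Its versal rings are thus quotients of the lifting rings, of dimension $4+[F_w:\Q_p]$.
\end{itemize}
A direct sum decomposition is an idempotent endomorphism. So the inverse image $\mathcal Y$ of $\mathcal Z$ under $\oplus:\cX_2\times\cX_2\to\cX_4$ is affine and of finite type over $\mathcal Z$, and hence algebraic. By the claim, $(s,s')$ defines a map $\operatorname{Spf}A\to\mathcal Y$. It extends to $\Spec A$, and factors through $\mathcal Y_{\mathrm{red}}$ because $A$ is reduced. Thus $s|_{G_{F_w}}$ maps to $\cX_{2,\mathrm{red}}$, and so factors through a quotient of the lifting ring of dimension $4+[F_w:\Q_p]$.

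At $w\nmid p$ the lifting ring modulo $\varpi$ has dimension $4$ \cite[Theorem 2.5]{Sh}. Let $e$ be the number of places of $F$ above $S$. Add $4e-1$ framing variables to $A$, apply Lemma \ref{TW} to the $s_N$, and pass to the limit. The resulting power series ring over $A$ is finite over a ring of dimension at most $4e+2f_F+(4|Q|-4f_F)$. This gives (2).
\end{proof}

\section{A lift to characteristic zero}
Although the eigenclass need not lift at any finite level, it lifts in the limit.

\begin{proposition}\label{lift}
There are sets $Q_N$ of Taylor--Wiles primes of level $N$ and constant cardinality, and a lift $r:\Gamma_K\to GL_2(\cO)$ of $\rb$, such that:
\begin{enumerate}
\item For every Dirichlet character $\chi$ of $p$-power order, $r\otimes\chi$ is pro-cuspidal over $K$, and its restriction is pro-cuspidal over $L$. Here the primes dividing the conductor of $\chi$ are added to $S$.
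\item $r$ is de Rham above $p$, with weights $\{0,3\}$ at one embedding of $K$ and $\{1,2\}$ at the other.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $F=K$, good sets $Q_N$, and $\Lambda=\cO[[\Z_p^{4|Q|}]]$, which maps onto each $\cO[\Delta_{Q_N}]$. Let $\m$ be the maximal ideal attached to $\rb$. By the Hochschild--Serre spectral sequence, $\m$ still occurs if we shrink the level. So we can choose a decomposed $\tU$ with Levi part $U$ such that $H^*(X_U,k)_\m\neq0$ and $\cV=\wedge^2\mathfrak n^\vee$ is trivial modulo $\varpi$. Write $U_N$ for the Levi part of $\tU_1(Q_N)$.

The spaces $X_U$ have the homotopy type of $2$-complexes, and $\rb$ is irreducible. So the localized cohomology lies in degrees $1$ and $2$. The spectral sequence of U2 therefore degenerates at $\tm$, and $H^2(X_{U_N},\cV)_\m$ is a subquotient of $H^4(\partial\tX_{\tU_1(Q_N)},\cO)_{\tm}$. By U1 the latter is a quotient of $H^4(\tX_{\tU_1(Q_N)},\cO)_{\tm}$. Consequently
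\begin{equation}\label{acts}
T_{Q_N}(\tU)\ \text{ acts on }\ H^2(X_{U_N},\cV)_\m .
\end{equation}

The rational cohomology at $\m$ vanishes, so $H^1(X_U,\cV/\varpi)_\m$ and $H^2(X_U,\cV/\varpi)_\m$ have the same dimension $m\geq1$. The Hecke operators at $Q_N$ cut out a summand of $R\Gamma(X_{U_N},\cV)_\m$ which is perfect over $\cO[\Delta_{Q_N}]$ and specializes to $R\Gamma(X_U,\cV)_\m$ \cite[Lemmas 6.5.8, 6.5.9]{ACC}. Its $H^2$, say $P_N$, is thus the cokernel of an $m\times m$ matrix with entries in the maximal ideal. Let $T_N$ be the algebra generated over $\Lambda$ by the spherical operators on $P_N$. Apply Lemma \ref{patch}. The limit of the $P_N$ is a nonzero $\Lambda$-module with a square presentation, so $\dim\T\geq4|Q|$.

There are Galois representations $r_N$ with values in $T_N/I_N$, where $I_N$ is nilpotent of bounded exponent (\cite{Sch}, \cite[Theorem 2.3.7]{ACC}). Their limit gives a lift of $\rb$ over each quotient domain $A$ of $\T$. It is pro-cuspidal by (\ref{acts}). By Proposition \ref{hecke}(1), the $\delta_{v,i}$ are integral over the ring of traces. So Proposition \ref{dim} gives $\dim\T/\varpi\leq4|Q|-1$. Hence $\varpi$ is not nilpotent in $\T$, and after enlarging $\cO$ there is a homomorphism $\T\to\cO$. Let $r$ be the resulting lift.

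Given $\chi$, shrink $U$ to $U'$ at the primes dividing its conductor, so that $\chi\circ N_{K/\Q}\circ\det$ is trivial on $U'$. The trace map $H^2(X_{U'_N},\cV)\to H^2(X_{U_N},\cV)$ is onto, since $2$ is the top degree. Multiplication by $\chi\circ N_{K/\Q}\circ\det$ is an automorphism of its source which twists the Hecke operators. Applying (\ref{acts}) at level $U'$ shows that $r\otimes\chi$ is pro-cuspidal over $K$. Proposition \ref{hecke}(2) gives the assertion over $L$.

By Proposition \ref{dim}(1), $r$ has two of the weights $0,1,2,3$ at each embedding. The centre of $GL_2$ acts on $\cV$ through $N_{K/\Q}^{\pm2}$, and $\det r_N(\Frob_v)=q_vT_{v,2}$. So $\det r$ has weight $1\pm2$ at each embedding, and this weight must be $3$. Since $r\oplus r'$ has distinct weights, (2) follows.
\end{proof}

\section{Selmer groups of twists}
Put $\Theta^+=\Hom(r',r)=r\otimes r^c\otimes\epsilon^3$ and $\Theta^-=(\Theta^+)^\vee$. They lift $M^\pm$, and have weights $\pm1,\pm2$ at each embedding. Twisting $r$ by $\chi$ twists $\Theta^\pm$ by $\chi^{\pm2}$.

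Let $\chi$ have $p$-power order, and let $S_\chi$ be the union of $S$ and the primes dividing its conductor. Let $\Sel^\pm(\chi)$ be the group of classes in $H^1(G_{L,S_\chi},M^\pm)$ which, at each $w$ above $S_\chi$, lie in the image of $H^1(L_w,\Theta^\pm\otimes\chi^{\pm2})$. At $w|p$ we require them to lie in the image of the subgroup $H^1_g$ of de Rham classes.

\begin{proposition}\label{selmer}
There is a $\chi$ such that $\dim\Sel^+(\chi)=\dim\Sel^-(\chi)=f$.
\end{proposition}
\begin{proof}
First twist $r$ by a character of $p$-power order and large $p$-power conductor. We can thus assume that $D_{\mathrm{cris}}(\Theta^\pm(1)[1/p])=0$ over each $L_w$, $w|p$. Then $H^1_g=H^1_f$. By Lemma \ref{twist}(1), the local cohomology at the other places above $S$ vanishes. At $w|p$, $H^1(L_w,\Theta^\pm)$ is free, with reduction $H^1(L_w,M^\pm)$, and $H^1_g$ is a direct summand.

\emph{The conditions at auxiliary primes.} Choose $a$ such that $\zeta=\zeta_{p^a}$ satisfies $|\zeta-1|>|\varpi|$. Call $q\notin S$ \emph{auxiliary} if it splits completely in $L(\zeta)$, and Frobenius on $M^\pm$ is semisimple with $1$ as a simple eigenvalue. Let $\chi_q$ be a character of conductor $q$ and order $p^a$. We consider products $\chi=\chi_{q_1}\cdots\chi_{q_n}$, for distinct auxiliary primes, which are trivial on the decomposition group at $p$.

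Let $w|q_i$. The lattice $\Theta^\pm$ is unramified at $w$, since $q_i\notin Q_N$ for large $N$. Only a rank one summand of $\Theta^\pm\otimes\chi^{\pm2}$ has cohomology. Its character $\eta$ is congruent to $\chi^{\pm2}$ modulo $\varpi$, and its $H^1$ is generated by the cocycle $(\eta-1)/(\zeta-1)$. So $H^1(L_w,M^\pm)=\Hom(G_{L_w},k)$ is a plane, and the local condition is the line spanned by the reduction of $(\chi-1)/(\zeta-1)$. This line is different from the unramified one.

\emph{The Euler characteristics.} Each $\Theta^\pm$ extends to $\Gamma_\Q$ in two ways, by tensor induction and by its twist by the quadratic character of $K$. The fixed space of $c$ has rank $1$ in one extension and $3$ in the other. Let $Y$ run over the reductions of these four extensions. Then $\Sel^\pm(\chi)$ is the direct sum of two Selmer groups $\Sel(Y)$ over $L^+$. Let $\Sel^*(Y)$ be the dual Selmer group. All these are $k[G]$-modules.

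Let $\theta$ be an irreducible representation of $G$. Apply the Greenberg--Wiles formula over $\Q$ to $Y\otimes\theta$. The prime $p$ contributes $2\dim\theta$, since there are two negative weights. The real place contributes $-\dim Y^c\cdot\dim\theta$, because $L^+$ is totally real. All other terms vanish. The total is $\pm\dim\theta$.

So of the two modules $\Sel(Y)$ and $\Sel^*(Y)$, one is the direct sum of $k[G]$ and the dual of the other. Call the first \emph{large} and the second \emph{small}. For each sign, exactly one of the two groups $\Sel(Y)$ is large. It is therefore enough to make the four small groups vanish. Suppose that one of them contains $x_0\neq0$. We find an auxiliary prime $q$ such that:
\begin{enumerate}
\item[(i)] $\chi_q$ is trivial at $p,q_1,\dots,q_n$;
\item[(ii)] each large group maps onto the sum of the unramified local groups at the places above $q$;
\item[(iii)] $x_0$ is nonzero at a place above $q$.
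\end{enumerate}
By (i), passing from $\chi$ to $\chi\chi_q$ only replaces the unramified lines above $q$ by other lines. By (ii) and global duality, the small groups do not grow when the conditions above $q$ are dropped. So each new small group consists of the old classes that vanish above $q$. By (iii) the total dimension of the small groups goes down, and we finish by induction.

\emph{The choice of $q$.} Let $\Omega_0$ be obtained from $L(\zeta)$ by adjoining $p^a$-th roots of $p,q_1,\dots,q_n$. Let $\Omega$ be its extension cut out by $\rb\oplus\rb^c$. The field $\Omega_0$ is solvable over $K$ and unramified at $q_0$. By Lemma \ref{twist}(2) there is $\sigma\in G_{\Omega_0}$ with eigenvalues $1,\frac14$ on both $\rb$ and $\rb^c$. Its eigenvalues on $M^+$ are $1,\frac14,\frac14,\frac1{16}$. So a prime of $L^+$ of degree one with Frobenius $\sigma h$, $h\in G_\Omega$, lies above an auxiliary prime $q$ satisfying (i).

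Denote the eight Selmer groups by $W_i$, and their coefficient modules by $Y_i$. An inertia element $\gamma$ at $q_0$ with scalar $\xi$ is central in $\Gal(\Omega/L^+)$, and acts on $Y_i$ by $\xi^{2}$ or $\xi^{-2}$. Hence the $W_i$ restrict injectively to $G_\Omega$. Let $\mathcal G$ be the image of $G_\Omega$ in $\bigoplus_i\Hom_k(W_i,Y_i)$. Since $Y_i$ is absolutely irreducible, the projection of $\mathcal G$ to each summand spans it over $k$. Since $\mathcal G$ is stable under $\gamma$, and $\xi^{2}$, $\xi^{-2}$ are not conjugate, $\mathcal G=\mathcal G_+\times\mathcal G_-$ according to the eigenvalue of $\gamma$. Each factor is a vector space over $\F_p(\xi^2)$.

Localization at our prime is the functional
\[ \lambda_i:W_i\to Y_i/(\sigma-1)Y_i\simeq k,\qquad x\mapsto x(\sigma h). \]
It depends affinely on the image of $h$ in $\mathcal G$, and on the $k$-span of $\mathcal G$ it takes all values. For each large $W_i$ choose $x_i$ generating a free $k[G]$-module. Condition (ii) holds if $\det(\lambda_i(gg'x_i))_{g,g'\in G}\neq0$ for each of them. These are nonzero polynomials of degree $f$ in $\lambda_i$. Condition (iii) is the non-vanishing of a nonzero linear form. On each of $\mathcal G_\pm$, the product of the relevant polynomials is nonzero of degree at most $4f+1<|\F_p(\xi^2)|$. So a suitable $h$ exists, and the Chebotarev theorem provides $q$.
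\end{proof}

\section{Proof of the Main theorem}
We first isolate the consequence of the congruence relation that we need.

\begin{lemma}\label{morita}
Let $A$ be an Artin local ring with residue field $\kappa$ of characteristic zero. Let a group $\Gamma'$ act on a finite free $A$-module $V$ and on a finite $A$-module $H$. Suppose that each $g\in\Gamma'$ acts on $H$ as a root of its characteristic polynomial on $V$. Let $\mathbf M$ be the Zariski closure of the group generated by $\Gamma'$ and the scalars in $GL(V\otimes\bar\kappa)$. Suppose that $\mathbf M$ is connected reductive, and that the weights of $V\otimes\bar\kappa$ have multiplicity one and form one Weyl orbit. Then every element of $A[\Gamma']$ which kills $V$ kills $H$.
\end{lemma}
\begin{proof}
Choose a coefficient field and extend scalars, so that $\kappa=\bar\kappa$. Let $\mathbf G$ be the Zariski closure of $\kappa^*\Gamma'$ in $GL_\kappa(V)\times GL_\kappa(H)$. The polynomial relation holds on all of $\mathbf G$. So the kernel of $\mathbf G\to\mathbf M$ is unipotent. Hence $\mathbf G$ is connected, and we may identify $\mathbf M$ with a Levi subgroup.

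By the relation, every weight of $H$ is a weight of $V_0=V\otimes_A\kappa$. So as modules over $\mathbf M$ and $A$ we have $V=V_0\otimes_\kappa A$ and $H=V\otimes_AW$ for some $A$-module $W$. For $X\in\operatorname{Lie}\mathbf G$ put $D(X)=X_H-X_V\otimes1$. The linear map $D$ is $\mathbf M$-equivariant and vanishes on $\operatorname{Lie}\mathbf M$.

Let $X$ have weight zero in the Lie algebra of the unipotent radical. Let $u$ be an element of the maximal torus with distinct eigenvalues on $V_0$. Then $u\exp X$ acts on the weight spaces of $V$ by elements of $A$ with distinct residues. By the relation, it acts on the weight spaces of $H$ by the same elements. So $D(X)=0$. The centre of $\mathbf M$ acts trivially on $\operatorname{Lie}\mathbf G$, so each irreducible summand has a nonzero vector of weight zero. Hence $D=0$, and $\mathbf G$ acts on $H=V\otimes_AW$ through $V$.
\end{proof}

\subsection{The patched module}
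Take $F=L$. Replace $r$ by $r\otimes\chi$ and $S$ by $S_\chi$, for $\chi$ as in Proposition \ref{selmer}. Replace $Q_N$ by the set of places above it, and enlarge this to a good set of constant cardinality $|Q|$. We arrange that it contains two places $v_1,v_2$, each of which is the only place of $Q_N$ above its rational prime. The lift $r$ remains pro-cuspidal, for a level $\tU$.

Apply Lemma \ref{patch} to the modules $H_{Q_N}$ and the algebras $T_{Q_N}(\tU)$, with $\Lambda=\cO[[\Z_p^{4|Q|}]]$. We obtain a finite free $\Lambda$-module $H$, faithful over $\T$, and a pseudocharacter $t:\Gamma_L\to\T$. The group $\Gamma'=\Gamma_{L'}$ acts on $H$ and satisfies the relation of Proposition \ref{ES}, for a character $\nu:\Gamma'\to\T^*$. The lift $r$ gives $z:\T\to\cO$ with $z\circ t=\tr(r\oplus r')$. The module $H$ is Cohen--Macaulay, and $\T$ is equidimensional of dimension $4|Q|+1$.

Let $\cE,B,C$ be attached to $t$, and put $I=BC\subset\fp=\ker z$. Over a quotient domain of $\T/(I,\varpi)$, $t$ is the trace of $s\oplus s'$ for a lift $s$ of $\rb$. This lift is pro-cuspidal: the elements $t(e_1ge_2h)$ vanish modulo $J$, so the same is true at level $Q_N$ for most $N$. By Proposition \ref{dim}, $\dim\T/I\leq4|Q|-2f+2$. Thus $I$ has height at least $2f-1\geq3$.

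Let $\cU$ be the complement of $V(I)$ in $\Spec\T_\fp$. It is dense. Denote by $\mathcal H$ the sheaf defined by $H$ on $\cU$. The depth of $H_\fp$ along $I$ is at least $2f-1$, so
\begin{equation}\label{depth}
H^0(\cU,\mathcal H)=H_\fp,\qquad H^i(\cU,\mathcal H)=0\quad(1\leq i\leq 2f-3).
\end{equation}
On $\cU$, the modules $C$ and $B$ define a line bundle $\cC$ and its inverse. A column of $\cE$ is a representation $\rho$ of $\Gamma_L$, with trace $t$, on the bundle $\cO_\cU^{\oplus2}\oplus\cC^{\oplus2}$. Let $V$ be the representation (\ref{V}) of $\Gamma'$. Since $\wedge^2\rho\simeq\cO_\cU\oplus\cC^{\oplus4}\oplus\cC^{\otimes2}$, as a bundle
\begin{equation}\label{weights}
V\simeq\bigoplus_{j=0}^{2f}(\cC^{\otimes j})^{\oplus m_j},\qquad m_j>0.
\end{equation}

\subsection{Generators of the line bundles}
We claim that $\cC^{-1}$ is generated by $f$ elements of $B$, and $\cC$ by $f$ elements of $C$. We treat $B$; the other case is the same with $M^-$ for $M^+$.

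Let $\cE',B'$ be attached to the image of $t$ in $\T'=\T_{\mathrm{red}}$. On $\cU_{\mathrm{red}}$, $B'$ defines the restriction of $\cC^{-1}$. So it is enough to show that $B'_\fp$ has $f$ generators. Regard $\cO$ as a $\T'$-module by $z$. By Nakayama's lemma, we must show that the free $\cO$-module $\Hom_{\T'}(B',\cO)$ has rank at most $f$.

Let $Z$ be an $\cE'$-module of finite cardinality. Since $\cE'$ embeds in a finite free $\T'$-module by traces, the Artin--Rees lemma shows that $Z$ is a module over the finite algebra $(\T'/J)[\Gamma_L]/\ker(t\bmod J)$, for some open $J$. By \L o\'s's theorem this algebra equals $(\T'/J)[G_L]/\ker(t_{Q_N}\bmod J)$ for most $N$. The latter is a quotient of a subalgebra of $\prod\End(\rho_\Pi)$. So the action on $Z$ is a limit of actions of $G_{L,S\cup Q_N}$, each a subquotient of a lattice in a sum of representations $\rho_\Pi$.

Now $\phi\in\Hom_{\T'}(B',\cO)$ defines an extension of $r'$ by $r$, that is, a cocycle $x_\phi:\Gamma_L\to\Theta^+$. Apply the last paragraph to the finite quotients of this extension. It follows that $x_\phi$ is continuous on decomposition groups. At $w|p$, the $\rho_\Pi$ become semistable over a fixed extension, with weights in $[0,3]$. By Liu's theorem \cite[Theorem 1.0.2]{Liu}, a lattice whose finite quotients are all subquotients of such lattices is itself semistable. So $x_\phi$ is de Rham at $w$.

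Further, $x_\phi\bmod\varpi$ is a limit of cocycles of $G_{L,S\cup Q_N}$. At the places above $Q_N$ we have $H^1(L_w,M^+)=0$, because $\bar\rho(\Frob_w)$ has distinct eigenvalues and $q\equiv1\bmod p$. So these cocycles are unramified outside $S$, and most of them are equal. We obtain a class in the Selmer group of Proposition \ref{selmer}. It is nonzero if $\phi\not\equiv0\bmod\varpi$. Hence the rank is at most $f$, as claimed.

\subsection{The Galois action}
Let $\fq\in\cU$ have height at most one, and let $\rho_\fq$ be the specialization of $\rho$ over an algebraic closure of the residue field. It is irreducible, since $I\not\subset\fq$.

It stays irreducible on the third derived subgroup $\Gamma''$ of $\Gamma'$. Indeed, $\Gamma''$ is normal in $\Gamma_L$, so the restriction is semisimple. The traces of its constituents are integral over $\T/\fq$, and their reductions add up to $\tr\rb+\tr\rb'$. On $\Gamma''$, $\rb$ and $\rb'$ are irreducible and distinct. So a reducible restriction would have two constituents, distinguished by their reductions. Each would be stable under $\Gamma_L$, which is impossible.

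The prime $\fq\cap\Lambda$ has height at most one and does not contain $\varpi$. So it cannot contain both a nontrivial relation $\prod_i\delta_{v_1,i}^{a_i}-1$ and a nontrivial relation $\prod_i\delta_{v_2,i}^{b_i}-1$. For one of the two places, then, a generator of tame inertia has multiplicatively independent eigenvalues on $\rho_\fq$. Also $\rho$ is unramified at the other places above the same prime of $K$. Hence the Zariski closure $\mathbf H$ of $\Gamma'$ in $\prod_\tau GL(\rho_\fq^\tau)$ contains a maximal torus of each factor.

The group $\mathbf H$ is reductive, as it is irreducible on each factor. So its identity component is a product of block diagonal groups. In each factor $\Gamma'$ permutes at most four blocks, so $\Gamma''$ preserves them, and there is only one. Thus $\mathbf H=\prod_\tau GL_4$.

Lemma \ref{morita} now applies over $\T_\fq/\fq^j$ for every $j$. By Burnside's theorem and Nakayama's lemma, $\T_\fq[\Gamma']$ maps onto $\End(V_\fq)$. By the lemma, the action on $H_\fq$ factors through this matrix algebra. Put $\cW=\mathcal Hom_{\Gamma'}(V,\mathcal H)$. Then the evaluation map
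\[ V\otimes\cW\to\mathcal H \]
is an isomorphism at $\fq$. The sheaf $\cW$ is the kernel of a map between finite sums of copies of $V^\vee\otimes\mathcal H$, so it satisfies Serre's condition $S_2$. So does $\mathcal H$. The map is therefore an isomorphism on all of $\cU$.

\subsection{The Koszul complexes}
Put $\cF_j=\cC^{\otimes j}\otimes\cW$ and $N_j=H^0(\cU,\cF_j)$. By (\ref{weights}), $\cF_j$ is a direct summand of $\mathcal H$ for $0\leq j\leq2f$. Since $f-1\leq2f-3$, (\ref{depth}) shows that for these $j$ the module $N_j$ is finite over $\T_\fp$ and generates $\cF_j$, and that
\[ H^i(\cU,\cF_j)=0\qquad(1\leq i\leq f-1). \]
The $f$ generators of $\cC$, and those of $\cC^{-1}$, give exact Koszul complexes
\begin{gather*}
0\to\cF_0\to\cF_1^{\oplus f}\to\cdots\to\cF_{f-1}^{\oplus f}\to\cF_f\to0,\\
0\to\cF_{2f-1}\to\cF_{2f-2}^{\oplus f}\to\cdots\to\cF_f^{\oplus f}\to\cF_{f-1}\to0.
\end{gather*}
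By the vanishing, the last map in each is surjective on global sections. Hence $N_f=CN_{f-1}$ and $N_{f-1}=BN_f$, so that $N_f=IN_f$. Since $I\subset\fp$, Nakayama's lemma gives $N_f=0$. Then $\cF_f=0$, so $\cW=0$ and $\mathcal H=0$. This is impossible, because $H$ is faithful and $\cU$ is not empty.

So the assumption that $\rb|_{G_L}$ is not modular is false. This proves Theorem \ref{main}.\qed

\begin{remark}
The proof introduces auxiliary primes, and does not give the optimal level over $L$. That $K$ is imaginary quadratic is used in Proposition \ref{lift}, where we need the mod $p$ cohomology to lie in two consecutive degrees. The last step needs $f\geq2$, so it does not give descent from $L$ to $K$. The analogue for torsion classes of the description of the image of base change in \cite{R2, CR} is not settled here.
\end{remark}

\begin{thebibliography}{BLGGT}
\bibitem[ACC]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, Potential automorphy over CM fields, Ann. of Math. 197 (2023).
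\bibitem[AC]{AC} J. Arthur and L. Clozel, Simple algebras, base change, and the advanced theory of the trace formula, Ann. of Math. Studies 120, 1989.
\bibitem[AGI]{AGI} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, Potential automorphy and change of weight, Ann. of Math. 179 (2014).
\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, Families of Galois representations and Selmer groups, Ast\'erisque 324 (2009).
\bibitem[BV]{BV} N. Bergeron and A. Venkatesh, The asymptotic growth of torsion homology for arithmetic groups, J. Inst. Math. Jussieu 12 (2013).
\bibitem[BLR]{BLR} N. Boston, H. Lenstra and K. Ribet, Quotients of group rings arising from two-dimensional representations, C. R. Acad. Sci. Paris 312 (1991).
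\bibitem[CG]{CG} F. Calegari and D. Geraghty, Modularity lifting beyond the Taylor--Wiles method, Invent. Math. 211 (2018).
\bibitem[CV]{CV} F. Calegari and A. Venkatesh, A torsion Jacquet--Langlands correspondence, Ast\'erisque 409 (2019).
\bibitem[Ca]{Ca} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. 161 (2012); Monodromy and local-global compatibility for $l=p$, Algebra Number Theory 8 (2014).
\bibitem[CN]{CN} A. Caraiani and J. Newton, On the modularity of elliptic curves over imaginary quadratic fields, arXiv:2301.10509.
\bibitem[CS]{CS} A. Caraiani and P. Scholze, On the generic part of the cohomology of non-compact unitary Shimura varieties, Ann. of Math. 199 (2024).
\bibitem[CR]{CR} L. Clozel and C. S. Rajan, Solvable base change, J. Reine Angew. Math. 772 (2021).
\bibitem[EG]{EG} M. Emerton and T. Gee, Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts, Ann. of Math. Studies 215, 2023.
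\bibitem[EGH]{EGH} M. Emerton, T. Gee and E. Hellmann, An introduction to the categorical $p$-adic Langlands program, arXiv:2210.01404.
\bibitem[Ki]{Ki} M. Kisin, Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).
\bibitem[Ko]{Ko} T. Koshikawa, On the generic part of the cohomology of local and global Shimura varieties, arXiv:2106.10602.
\bibitem[La]{La} R. P. Langlands, Base change for $GL(2)$, Ann. of Math. Studies 96, 1980.
\bibitem[Lip]{Lip} M. Lipnowski, Equivariant torsion and base change, Algebra Number Theory 9 (2015).
\bibitem[Liu]{Liu} T. Liu, Torsion $p$-adic Galois representations and a conjecture of Fontaine, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[MR]{MR} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, Invent. Math. 181 (2010).
\bibitem[Mok]{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, Mem. Amer. Math. Soc. 235 (2015).
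\bibitem[Ne]{Ne} J. Nekov\'a\v r, Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[NT]{NT} J. Newton and J. Thorne, Torsion Galois representations over CM fields and Hecke algebras in the derived category, Forum Math. Sigma 4 (2016).
\bibitem[R1]{R1} C. S. Rajan, On the vanishing of the measurable Schur cohomology groups of Weil groups, Compos. Math. 140 (2004).
\bibitem[R2]{R2} C. S. Rajan, On the image and fibres of solvable base change, Math. Res. Lett. 9 (2002).
\bibitem[Sc1]{Sch} P. Scholze, On torsion in the cohomology of locally symmetric varieties, Ann. of Math. 182 (2015).
\bibitem[Sc2]{Sch2} P. Scholze, On the $p$-adic cohomology of the Lubin--Tate tower, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Sh]{Sh} J. Shotton, The Breuil--M\'ezard conjecture when $l\neq p$, Duke Math. J. 167 (2018).
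\bibitem[St]{St} R. Stanley, Linear Diophantine equations and local cohomology, Invent. Math. 68 (1982).
\bibitem[TV]{TV} D. Treumann and A. Venkatesh, Functoriality, Smith theory, and the Brauer homomorphism, Ann. of Math. 183 (2016).
\bibitem[We]{We} T. Wedhorn, Congruence relations on some Shimura varieties, J. Reine Angew. Math. 524 (2000).
\bibitem[Wu]{Wu} Z. Wu, $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas, arXiv:2110.10350.
\end{thebibliography}

\end{document}
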